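# The length of symmetric basic sequences in finite-dimensional normed spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $K>1$. We prove that every $n$-dimensional normed space contains a $K$-symmetric basic sequence of length $4^{(1-o(1))\log n/\log\log n}$, and that this is best possible, including the base $4$. We also prove that much longer unconditional sequences always exist.

## 1. Introduction

All spaces are real and logarithms are natural. Nonzero vectors $y_1,\dots,y_m$ are *$K$-symmetric* if
$$\Big\|\sum_j \pm a_{\pi(j)}y_j\Big\|\le K\Big\|\sum_j a_jy_j\Big\|$$
for all scalars $a_j$, all signs and all permutations $\pi$. They are *$K$-unconditional* if this holds for the identity permutation. Let $S_K(n)$, respectively $U_K(n)$, be the largest $m$ such that every $n$-dimensional normed space contains a $K$-symmetric, respectively $K$-unconditional, sequence of length $m$.

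**Previous results.** The problem of estimating these quantities goes back to Amir and Milman [2, 3], who obtained sequences of polynomial length under additional assumptions such as cotype. Gowers [7, 8] obtained nearly sharp results on symmetric *block bases* for several classes of bases; see also [9].

For arbitrary spaces, the best earlier bounds that I know are
$$\exp\big(c_K\sqrt{\log n}\big)\le S_K(n)\le U_K(n)\le n^{1/2+o(1)}.$$
The lower bound comes from the theorem of Alon and Milman [1], which produces a copy of $\ell_2^m$ or $\ell_\infty^m$. That theorem is still the benchmark in recent work on unconditional subspaces [11, 14]. The upper bound goes back to Figiel and Johnson [5]. It also follows from the saturation theorem of Szarek and Tomczak-Jaegermann [15].

**New results.** We determine the asymptotics of $\log S_K(n)$.

**Theorem A.** *For every fixed $K>1$,*
$$\log S_K(n)=(\log 4+o(1))\,\frac{\log n}{\log\log n}.$$
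*The upper bound remains valid for $K=\exp((\log n)^{o(1)})$.*

In particular, symmetric sequences of polynomial length need not exist. The unconditional problem has a different answer.

**Theorem B.** *Let $X$ have dimension $n$.*

*(a) For large $n$, $X$ contains a $C\log^2 n$-unconditional sequence of length $\lfloor\sqrt n/\log^3 n\rfloor$.*

*(b) For $K>1$ and $n\ge n_0(K)$, we have $U_K(n)\ge n^{1/(16\log\log\log n)}$.*

The exponent $1/2$ in (a) is optimal (see §5). I do not determine whether $U_K(n)$ is at least a power of $n$.

**Method.** The proof of Theorem B(a) uses the decoupling idea of [15]. There a space is built from random blocks, and one conditions on one group of blocks so that the others are independent of what that group determines. The resulting probabilities are small enough to beat a large net. In [15] this forces a prescribed structure into every large subspace. Here we use it to extract a regular subspace (§5). The proof of Theorem A also conditions on groups of random blocks, at every scale (Lemma 2).

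When random blocks fail to be symmetric, we obtain a recursion that brings us closer to $\ell_\infty$. Solving the recursion gives the constant $4$. The matching example iterates the operation $V\mapsto\ell_q^k(V)$ that underlies [15].

## 2. Notation and tools

We write $|a|$ for the Euclidean norm, $g$ for a standard Gaussian vector, and $\varepsilon_i$ for independent random signs. The letter $C$ denotes absolute constants. For a finite family $(x_i)_{i\in I}$ in $X$, put $Ta=\sum a_ix_i$ and
$$\psi(S)=\max_\pm\Big\|\sum_{i\in S}\pm x_i\Big\|,\qquad \phi(\delta)=\mathbb E\Big\|\sum_i\xi_i\varepsilon_ix_i\Big\|,$$
$$\chi(t)=\max\{\|Ta\|:\ \|a\|_\infty\le1,\ |a|^2\le t\}.$$
Here the $\xi_i$ are independent $\{0,1\}$-variables of mean $\delta$, independent of the signs. All three functions are nondecreasing.

We use the following known facts.

**(F1)** (Dvoretzky–Rogers and Milman; see [13].) If $\dim X=n$, there are at least $n/2$ vectors with $\|x_i\|\ge1$ and $\|Ta\|\le2|a|$. If moreover $\mathbb E\|Tg\|\ge C_K\sqrt m$, then $X$ contains a $K$-isomorphic copy of $\ell_2^m$.

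**(F2)** (Talagrand's convex distance inequality [17].) Let $\mathcal A$ be a subset of a finite product probability space. Let $\mathcal A_t$ be the set of $\omega$ for which some random element $\omega'$ of $\mathcal A$ satisfies $\sum_i\mathbb P(\omega_i'\ne\omega_i)^2\le t$. Then $\mathbb P(\mathcal A)\,\mathbb P(\mathcal A_t^c)\le e^{-t/4}$.

**(F3)** (Talagrand [16].) If $p$ is a seminorm on $\mathbb R^I$ with $\mathbb Ep(g)\le\nu$, there are vectors $v_l$, $l\ge1$, with
$$|v_l|^2\le1/\log(l+2),\qquad p(a)\le C\nu\sup_l|\langle v_l,a\rangle|.$$
Conversely, any vectors obeying the first inequality satisfy $\mathbb E\sup_l|\langle v_l,g\rangle|\le C$.

**(F4)** (James [10].) Suppose $m^r$ vectors of norm at least $1$ satisfy $\|Ta\|\le(1+\eta)^r\|a\|_\infty$, where $0<\eta<1$. Then their span contains a $\frac{1+\eta}{1-\eta}$-symmetric sequence of length $m$.

To see this, split the vectors into $m$ equal groups. Either one group satisfies the hypothesis with $r-1$, or each has a signed sum of norm greater than $(1+\eta)^{r-1}$. Induction and rescaling reduce us to $r=1$. In that case the triangle inequality gives $\|Ta\|\ge(1-\eta)\|a\|_\infty$.

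**(F5)** (Nets.) Let $N$ be a norm on $\mathbb R^m$ and let $Y:\mathbb R^m\to X$ be linear. Suppose that for every $a$ there is a scalar multiple $a'$ of a point of $\mathcal N$ with $N(a-a')\le3\eta N(a)$. If $\big|\|Ya\|-N(a)\big|\le\eta N(a)$ on $\mathcal N$ and $\eta$ is small, then $\|Ya\|=(1+O(\eta))N(a)$ everywhere.

Given $K>1$, fix $\eta=\eta(K)$ so small that the distortions in (F4) and (F5) are at most $K$.

**Lemma 1.** *Let $\omega_i$ $(i\in I)$ and $\zeta$ be independent finite-valued random variables. Let $z\in X$ and $|c_i(\omega_i,\zeta)|\le\alpha$, and put*
$$Z(\omega)=\mathbb E_\zeta\Big\|z+\sum_i c_i(\omega_i,\zeta)x_i\Big\|.$$
*Then $\mathbb P\big(|Z-\mathbb EZ|>20\alpha\chi(t)\big)\le4e^{-t/4}$ for $t\ge1$.*

*Proof.* Let $\mathcal A=\{Z\le u\}$ and $\omega\in\mathcal A_t$, with $\omega'$ as in (F2). For every $\zeta$,
$$|c_i(\omega_i,\zeta)-\mathbb E_{\omega'}c_i(\omega_i',\zeta)|\le2\alpha\,\mathbb P(\omega_i'\ne\omega_i).$$
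Convexity of the norm gives $Z(\omega)\le u+2\alpha\chi(t)$. By (F2), a median $\mu$ of $Z$ therefore satisfies
$$\mathbb P\big(|Z-\mu|>2\alpha\chi(t)\big)\le4e^{-t/4}.$$
Since $\chi(t)\le\sqrt t\,\chi(1)$ for $t\geq1$, integration gives $|\mathbb EZ-\mu|\le2(1+4\sqrt\pi)\alpha\chi(1)\le18\alpha\chi(1)$. ∎

## 3. The lower bound in Theorem A

Throughout this section, $d$ is a fixed positive integer, $L$ is an integer that is sufficiently large in terms of $K$ and $d$, and
$$m=L^d,\qquad A=20d/\eta .$$

### 3.1. Random blocks

**Lemma 2.** *Suppose a family of nonzero vectors satisfies*
$$\phi(L^{j-d})\ge A\chi(L^{j+2})\qquad(0\le j<d).$$
*Then its span contains a $K$-symmetric sequence of length $m$.*

*Proof.* Give each $i\in I$ an independent uniform label $\ell_i\in\{1,\dots,m\}$, and put
$$Ya=\sum_i\varepsilon_ia_{\ell_i}x_i,\qquad N(a)=\mathbb E\|Ya\|.$$
The norm $N$ is invariant under permutations and changes of sign. Its value on the indicator of an $s$-element set is $\phi(s/m)$.

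Let $V$ consist of $0$ and the numbers $(1+\eta)^{-i}\ge\eta/m$ with $i\ge0$. Then $v=\#V\le C_\eta\log m$. Let $\mathcal N$ be the set of vectors whose coordinates have moduli in $V$. If $\|a\|_\infty=1$, rounding the moduli down gives $a'\in\mathcal N$ with $|a_l-a_l'|\le\eta|a_l|+2\eta/m$. Hence $N(a-a')\le3\eta N(a)$, as (F5) requires.

Fix $a\in\mathcal N$ and order the labels by decreasing $|a_l|$. Let $J_0=\emptyset$, and for $1\le j\le d$ let $J_j$ consist of the first $L^j$ labels. For $j<d$ put $\alpha_j=\max_{l\notin J_j}|a_l|$. At least $L^j$ coordinates of $a$ have modulus at least $\alpha_j$, so
$$\alpha_j\,\phi(L^{j-d})\le N(a).\tag{1}$$

Let $\mathcal F_j$ record, for each $i$, whether $\ell_i\in J_j$ and, if so, the pair $(\ell_i,\varepsilon_i)$. Put $Z_j=\mathbb E(\|Ya\|\mid\mathcal F_j)$. Then $Z_0=N(a)$ and $Z_d=\|Ya\|$.

Condition on $\mathcal F_j$. For each $i$ with $\ell_i\notin J_j$, set $\omega_i=(\ell_i,\varepsilon_i)$ if $\ell_i\in J_{j+1}$, and $\omega_i=*$ otherwise. These variables are independent. The variable $Z_{j+1}$ has the form in Lemma 1 with $\alpha=\alpha_j$: the variable $\zeta$ supplies independent signs and labels outside $J_{j+1}$, to be used when $\omega_i=*$. Therefore
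$$\mathbb P\big(|Z_{j+1}-Z_j|>20\alpha_j\chi(L^{j+2})\big)\le4\exp(-L^{j+2}/4).\tag{2}$$

The event in (2) depends on $a$ only through the list of its first $L^{j+1}$ labels, its values at those labels, and the multiset of its remaining moduli. As $a$ ranges over $\mathcal N$, the number of distinct events is thus at most
$$(2mv)^{L^{j+1}}(m+1)^v=\exp\big(o(L^{j+2})\big).$$
So with positive probability none of these events occurs, for any $j$. By (1) and the hypothesis, we then have
$$\big|\|Ya\|-N(a)\big|\le\frac{20d}{A}N(a)=\eta N(a)\qquad(a\in\mathcal N).$$
By (F5), the images under $Y$ of the unit vectors are $K$-symmetric. ∎

### 3.2. Sampling

Call $(x_i)_{i\in I}$ a **$(D,\nu)$-system** if all $\|x_i\|\ge1$ and
$$\|Ta\|\le D\|a\|_\infty+p(a)$$
for some seminorm $p$ with $\mathbb Ep(g)\le\nu$. Such a seminorm satisfies
$$p(a)\le2\nu|a|,\qquad \mathbb Ep(Qg)\le\|Q\|_{2\to2}\,\nu\tag{3}$$
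for every linear map $Q$ from a Euclidean space into $\mathbb R^I$. In particular, subfamilies of $(D,\nu)$-systems are $(D,\nu)$-systems.

The next lemma adapts the selector arguments of Talagrand [18, 19].

**Lemma 3.** *There is an absolute constant $C_0$ with the following property. Let $(x_i)_{i\in I}$ be a $(D,\nu)$-system, let $0<\delta\le1$, and suppose $\delta\,\#I\ge16$. Then some subfamily of size at least $\delta\,\#I/2$ is a $(D'+C_0\nu,\ C_0\sqrt\delta\,\nu)$-system, where*
$$D'=\min\{D,\ 4\delta D+8\phi(\delta)\}.$$

*Proof.* Let $J=\{i:\xi_i=1\}$. By Chebyshev's inequality, $\#J\ge\delta\,\#I/2$ with probability at least $3/4$.

Define the seminorm
$$q(a)=\inf_b\{\|Tb\|+p(b)+D\|a-b\|_\infty\}.$$
Then $\|Ta\|\le q(a)+p(a)$ and $q(a)\le\|Ta\|+p(a)$. Also $q(a)=\sup_{u\in U}\langle u,a\rangle$ for a symmetric set $U$ of vectors with $\|u\|_1\le D$.

Put $W=\sup_{u\in U}\sum_i\xi_i|u_i|$, so that $W\le D$. Symmetrization and contraction [12, Chapters 4 and 6] give
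$$\mathbb EW\le\delta D+2\,\mathbb Eq\big((\xi_i\varepsilon_i)_i\big)\le\delta D+2\phi(\delta)+4\nu .$$
Thus $W\le D'+16\nu$ with probability at least $3/4$. For $a$ supported on $J$ we have $q(a)\le W\|a\|_\infty$.

It remains to treat $p$. Take $v_l$ from (F3), put $h_l=\log(l+2)$, and let
$$W_l=\sum_i\xi_i\min\{1,\ h_l^2v_l(i)^2/\delta\}.$$
This is a sum of independent $[0,1]$-valued variables, and $\mathbb EW_l\le h_l$. Hence $\mathbb Ee^{W_l}\le e^{2h_l}$ and $\mathbb P(W_l>6h_l)\le(l+2)^{-4}$. So with probability at least $3/4$, $W_l\le6h_l$ for all $l$.

Fix $J$ for which all three events hold. The restriction of $v_l$ to $J$ has at most $6h_l$ coordinates with $v_l(i)^2>\delta/h_l^2$. Their moduli sum to at most $\sqrt{6h_l}\,|v_l|\le\sqrt6$. The remaining coordinates form a vector $v_l'$ with $|v_l'|^2\le6\delta/h_l$. For $a$ supported on $J$, therefore,
$$p(a)\le C\sqrt6\,\nu\|a\|_\infty+C\nu\sup_l|\langle v_l',a\rangle|.$$
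By (F3), the last term is a seminorm whose Gaussian mean is $O(\sqrt\delta\,\nu)$. ∎

### 3.3. A recursion

In this subsection, **assume that $X$ contains no $K$-symmetric sequence of length $m$.**

For integers $R\ge0$ and $h$, let $\Delta(R,h)\in[0,\infty]$ be the infimum of those $D$ for which $X$ contains a $(D,\ m^{-1}L^{-h/2})$-system of at least $L^R$ vectors. It is nondecreasing in both variables. Put
$$B=4(24A+4+C_0),\qquad F(R,h)=\log\big(\Delta(R,h)/B\big).$$

**Lemma 4.** *There is $R_0=R_0(K,d)$ such that $F(R,h)\ge1$ whenever $R\ge R_0$ and $h\ge-2d$.*

*Proof.* Choose $r$ with $(1+\eta)^r\ge eB+3C_0$. Put $R_0=2(dr+1)$ and $M=L^{dr+1}$. If the assertion fails, there is an $(eB,1)$-system of $M^2$ vectors.

Lemma 3 with $\delta=1/M$ yields an $(eB+C_0,\ C_0M^{-1/2})$-system of exactly $m^r\le M/2$ vectors. By (3), it satisfies $\|Ta\|\le(eB+3C_0)\|a\|_\infty$. Now (F4) contradicts our assumption. ∎

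**Lemma 5.** *Let $u\ge1$ be an integer and put $w=2u+3$. Suppose that*
$$R\ge R_0+d+w,\qquad h\ge\max(0,w-d),\qquad \Delta(R,h)<L^u.$$
*Then there is $j\in\{0,\dots,d-1\}$ such that, for every integer $i$ with $d-j\le i\le d$,*
$$F(R-j-w,\ h-j-w)+F(R-i-w,\ h+i)\le F(R,h).\tag{4}$$

*Proof.* Every pair appearing in (4) lies in the range of Lemma 4. Put $\nu=m^{-1}L^{-h/2}\le1/m$. Take a $(D,\nu)$-system of at least $L^R$ vectors with
$$\Delta(R,h)\le D\le\min\{2\Delta(R,h),L^u\}.$$
For $0\le j<d$, put
$$t_j=L^{j+w-1},\qquad \tau_j=\frac{2D}{\Delta(R-j-w,\ h-j-w)}\ge2.$$

For each $j$, choose a maximal collection of disjoint sets $S$ with $\#S\le t_j$ and $\psi(S)>\tau_j$. Take an extremal signed sum on each set and divide it by $\tau_j$. By (3), these vectors form a $(D/\tau_j,\ \sqrt{t_j}\,\nu)$-system. Since $D/\tau_j<\Delta(R-j-w,h-j-w)$, there are fewer than $L^{R-j-w}$ of them. The collection therefore covers fewer than $L^{R-1}$ indices.

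Delete the covered indices, for all $j$. At least $L^R/2$ indices remain. From now on $\psi,\phi,\chi$ refer to the remaining family. By maximality, $\psi(S)\le\tau_j$ whenever $\#S\le t_j$.

Suppose $\|a\|_\infty\le1$ and $|a|^2\le L^{j+2}$. At most $t_j$ coordinates of $a$ exceed $L^{-u}$ in modulus, and they contribute at most $\tau_j$ to $\|Ta\|$. By (3), the others contribute at most $DL^{-u}+2\nu L^{(j+2)/2}\le3$. Hence $\chi(L^{j+2})\le3\tau_j$. By Lemma 2 and our assumption on $X$, some $j$ satisfies
$$\phi(L^{j-d})<3A\tau_j .$$

For this $j$ and $d-j\le i\le d$, apply Lemma 3 with $\delta=L^{-i-u}$. We have $\delta D\le1$, $\phi(\delta)<3A\tau_j$ and $C_0\sqrt\delta\le L^{-i/2}$. The resulting system has at least $L^{R-i-u}/4\ge L^{R-i-w}$ members. Thus
$$\Delta(R-i-w,\ h+i)\le(24A+4+C_0)\tau_j\le\frac{B\,\Delta(R,h)}{\Delta(R-j-w,\ h-j-w)}.$$
This is (4). ∎

### 3.4. Solving the recursion

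**Lemma 6.** *Let $0<\lambda<\log4$. There are $H\ge3$ and $\kappa_0>0$ such that $\beta(x)=\min(x_+,H)^2$ satisfies*
$$e^{-\lambda(\sigma+\kappa)}\beta(x-\sigma-\kappa)+\max_{\rho\in\{1-\sigma,\,1\}}e^{-\lambda(\rho+\kappa)}\beta(x+\rho)\ \ge\ \beta(x)\tag{5}$$
*for all $x\ge0$, $0\le\sigma\le1$ and $0\le\kappa\le\kappa_0$.*

*Proof.* Choose $H\geq3$ with $2e^{-\lambda/2}(H-2)^2>H^2$. For $\kappa\le1$, neither side of (5) depends on $x$ once $x\ge H+2$. By compactness, it suffices to prove strict inequality when $\kappa=0$.

If $x\ge H-1$, the left side is at least $(e^{-\lambda\sigma}+e^{-\lambda(1-\sigma)})(H-2)^2>H^2$.

Now let $x\le H-1$, so that truncation at $H$ plays no role. We first show that
$$G:=(1-\sigma)^24^\sigma+\sigma^24^{1-\sigma}\le1.$$
With $z=2\sigma-1$,
$$G=(1+z^2)\cosh(z\log2)-2z\sinh(z\log2).$$
The coefficient of $z^{2j}$ is positive for $j\ge2$, because $2\log2<2j-1$. So $G$ is a convex function of $z^2$. It equals $1$ at $z^2=0$ and at $z^2=1$, which proves the bound.

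Since $x\le(1-\sigma)(x-\sigma)_++\sigma(x+1-\sigma)$, Cauchy–Schwarz gives
$$x^2\le4^{-\sigma}(x-\sigma)_+^2+4^{-(1-\sigma)}(x+1-\sigma)^2 .$$
Replacing $4$ by $e^\lambda$ strictly increases the right side, unless $\sigma=1$ and $x\le1$. In that case take $\rho=1$ and use $e^{-\lambda}(x+1)^2>x^2$. ∎

**Proposition 7.** *Let $K>1$ and $0<\lambda<\log4$. There are $d$ and $C_1$ such that the following holds for all large $L$, with $m=L^d$. If a finite-dimensional space $X$ contains no $K$-symmetric sequence of length $m$, then:*

*(a) the size $M$ of any $(D,0)$-system in $X$ with $3\le D<L$ satisfies*
$$\frac{\log M}{\log m}\le\frac{\log\log D}{\lambda}+C_1;$$

*(b) the dimension $n$ of $X$ satisfies*
$$\frac{\log n}{\log m}\le\frac{\log\log m}{\lambda}+C_1.$$

*Proof.* Take $d\ge\max(5,5/\kappa_0)$ and put $c=H^{-2}e^{-\lambda(R_0+2d)/d}$. We claim that, for $R\ge R_0$ and $h\ge-2d$,
$$\Delta(R,h)<L\quad\Longrightarrow\quad F(R,h)\ge c\,e^{\lambda R/d}\beta(h/d).\tag{6}$$

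We use induction on $R$. If $h<0$ or $R\le R_0+2d$, Lemma 4 gives (6). Otherwise apply Lemma 5 with $u=1$ and $w=5$. Both terms on the left of (4) are positive, so each is less than $F(R,h)$. The induction hypothesis therefore applies to both. Now use (5) with $x=h/d$, $\sigma=j/d$ and $\kappa=5/d$, taking $i=\rho d$ for the maximizing $\rho$. This proves (6).

(a) Let $R=\lfloor\log_LM\rfloor$. If $R<R_0$, the assertion holds for large $C_1$. Otherwise $\Delta(R,d)\le D<L$. Since $\beta(1)=1$, (6) gives $ce^{\lambda R/d}\le\log D$, as required.

(b) By (F1), $X$ contains a $(0,m)$-system of at least $n/2$ vectors. Choose an integer $t$ with $2^t\ge2(d+1)$, and put
$$W=3d+5,\qquad h_1=d+tW,\qquad R_1=\lfloor\log_Ln\rfloor-h_1-4d-2.$$
We may assume that $R_1-tW\ge R_0$, since otherwise $\log n/\log m$ is bounded. Lemma 3 with $\delta=L^{-h_1-4d-1}$ gives
$$\Delta(R_1,h_1)\le C_0m<L^{d+1}.$$

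Lemma 5 with $u=d+1$ and $i=d$, combined with monotonicity, gives $F(R-W,h-W)\le F(R,h)/2$. Apply this $t$ times, starting from $(R_1,h_1)$. The hypotheses of Lemma 5 hold at each step, and we obtain
$$F(R_1-tW,\ d)\le\tfrac12\log L.$$
In particular $\Delta(R_1-tW,d)\le B\sqrt L<L$. By (6), $ce^{\lambda(R_1-tW)/d}\le\log L$, which implies (b). ∎

Now let $0<\lambda'<\lambda<\log4$, and take
$$L=\Big\lfloor\exp\Big(\frac{\lambda'\log n}{d\log\log n}\Big)\Big\rfloor .$$
For large $n$ the inequality in (b) fails, so $S_K(n)\ge L^d$. Letting $\lambda'\to\log4$ proves the lower bound in Theorem A.

## 4. The upper bound in Theorem A

Fix integers $d,k\ge2$ and put $s=k^{d+1}$. For $j\in\mathbb Z$, define
$$\gamma_j=\tfrac18\,2^{-j/d},\qquad b_j=\gamma_{j-1}-\gamma_j,\qquad q_j=1/b_j.$$
The $q_j$ increase, and $q_j\ge4$ for $j\ge1-d$. Since $\gamma_{j-d-1}=2\gamma_{j-1}$,
$$b_{j-d}+\dots+b_j=\gamma_{j-1}+b_j.\tag{7}$$

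Let
$$X_0=\mathbb R,\qquad X_j=\ell_{q_j}^k(X_{j-1}).$$
We view $X_r$ as a space of functions on the leaves of the $k$-ary tree of height $r$. If $v$ is a node of height $j$, the restriction $x|_v$ to the leaves below $v$ belongs to $X_j$. Since $b_{j+1}+\dots+b_r\le\gamma_j$,
$$\|x\|\le k^{\gamma_j}\max_{\operatorname{height}(v)=j}\|x|_v\|.\tag{8}$$
Put $\theta_0=1/s$ and $\theta_j=2k^{-\gamma_{j-1}-b_j}$ for $j\ge1$.

**Lemma 8.** *If $z_1,\dots,z_s\in X_j$ all have norm greater than $\theta_j$, then $\|\sum\pm z_i\|>1$ for some choice of signs.*

*Proof.* This is clear for $j=0$. For $j\ge1$, let $q=q_{j-d}$. Define $\|\cdot\|'$ by replacing each exponent $q_l$ with $\min(q_l,q)$. By Hölder's inequality and (7),
$$\|z\|\le\|z\|'\le\|z\|\prod_{l=j-d}^jk^{1/q-b_l}=\tfrac12s^{1/q}\theta_j\|z\|.$$
All exponents of the lattice norm $\|\cdot\|'$ are at most $q$, and $q\ge2$. The inequalities of Jensen, Khintchine and Minkowski give
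$$\mathbb E\Big\|\sum\varepsilon_iz_i\Big\|'\ge\frac1{\sqrt2}\Big\|\Big(\sum|z_i|^q\Big)^{1/q}\Big\|'\ge\frac1{\sqrt2}\Big(\sum(\|z_i\|')^q\Big)^{1/q}\ge\frac{s^{1/q}\theta_j}{\sqrt2},$$
where $|z_i|$ is taken coordinatewise. Hence $\mathbb E\|\sum\varepsilon_iz_i\|\ge\sqrt2$. ∎

**Proposition 9.** *Let $r\geq1$ and $t=\lceil r\log_2k\rceil+3$. If $X_r$ contains a $K$-symmetric sequence of length $s^2+s$, then*
$$K\ge\frac{k^{b_r}}{(2r+1)t}.$$

*Proof.* Scale the sequence $(x_i)$ so that the largest norm of a signed sum of $s$ distinct members is $1$. Then every such sum has norm at least $1/K$.

Call $i$ *heavy* at a node $v$ of height $j$ if $\|x_i|_v\|>\theta_j$. By Lemma 8, fewer than $s$ indices are heavy at any node. Keep $s^2$ indices that are not heavy at the root, and choose a uniformly random $s$-element subset $I$ of them.

For a given node, the probability that $I$ contains at least $t$ heavy indices is at most $\binom st s^{-t}\le1/t!$. There are at most $2k^r<t!$ nodes. So we may fix $I$ containing fewer than $t$ heavy indices at every node.

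For $i\in I$, decompose
$$x_i=x_i^*+\sum_{j=0}^{r-1}x_i^{(j)}.$$
Here $x_i^{(j)}$ is the restriction of $x_i$ to the leaves below those nodes of height $j$ at which $i$ is heavy and above which it is never heavy. On the support of the remainder $x_i^*$, the index $i$ is not heavy at any leaf. Hence $\|x_i^*\|_\infty\le1/s$.

Let $v$ have height $j<r$. Fewer than $t$ of the vectors $x_i^{(j)}|_v$, $i\in I$, are nonzero. Each nonzero one has norm at most $\theta_{j+1}$, because $i$ is not heavy at the parent of $v$. By (8), for every choice of signs,
$$\Big\|\sum_{i\in I}\pm x_i^{(j)}\Big\|\le t\,k^{\gamma_j}\theta_{j+1}=2t\,k^{-b_{j+1}}\le2t\,k^{-b_r}.$$

By Hoeffding's inequality and $2k^re^{-t^2/2}<1$, some choice of signs satisfies $\|\sum_{i\in I}\pm x_i^*\|_\infty\le t/\sqrt s$. By (8), this vector has norm at most $tk^{1/8}/\sqrt s\le tk^{-b_r}$. For these signs,
$$\frac1K\le\Big\|\sum_{i\in I}\pm x_i\Big\|\le(2r+1)t\,k^{-b_r}.\qquad∎$$

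Given a large $n$, take
$$r=\lfloor(d-1)\log_2\log n\rfloor,\qquad k=\lceil n^{1/r}\rceil,$$
and let $X$ be any $n$-dimensional subspace of $X_r$. Then $t=O(\log n)$ and
$$b_r\log k\ge c_d\,\frac{(\log n)^{1/d}}{\log\log n}.$$
By Proposition 9, if $K\le\exp((\log n)^{1/(2d)})$ and $n$ is large, then $X$ has no $K$-symmetric sequence of length $s^2+s$. Finally,
$$\log(s^2+s)=\Big(\frac{d+1}{d-1}\log4+o(1)\Big)\frac{\log n}{\log\log n}.$$
Since $d$ is arbitrary, Theorem A is proved. ∎

## 5. Unconditional sequences

### Proof of Theorem B(a)

Put $\Lambda=\log n$ and $M=\lfloor\sqrt n/\Lambda^3\rfloor$. Choose $z_1,\dots,z_M$ independently and uniformly from the vectors $x_i$ in (F1). Every $f$ in the dual unit ball satisfies $\sum_if(x_i)^2\le4$. Hence
$$\mathbb P(|f(z_j)|>\theta)\le\frac8{n\theta^2}.$$

For each nonempty $S\subset\{1,\dots,M\}$, choose a set $\Phi_S$ of at most $(3\Lambda^2)^{\#S}$ functionals in the dual unit ball such that
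$$\max_{f\in\Phi_S}|f(y)|\ge(1-\Lambda^{-2})\|y\|\qquad\big(y\in\operatorname{span}(z_j:j\in S)\big).$$
This is possible by the volume bound for nets. Make the choice depend only on $(z_j)_{j\in S}$. Then the vectors $z_j$, $j\notin S$, are independent of $\Phi_S$.

Let $f\in\Phi_S$, and let $t$ be an integer with $(1-1/\Lambda)\#S\le t\le M$. Call $(S,f,t)$ *bad* if $|f(z_j)|>1/(2t\Lambda)$ for at least $t$ indices $j\notin S$. Conditionally on $(z_j)_{j\in S}$, this has probability at most
$$\binom Mt\Big(\frac{32t^2\Lambda^2}n\Big)^t\le\Big(\frac{32e\,t}{\Lambda^4M}\Big)^t.$$
For a given $t$, the number of pairs $(S,f)$ is at most
$$\Big(\frac{3e\Lambda^2M}t\Big)^{t+t/(\Lambda-1)}\le\Big(\frac{3e^3\Lambda^2M}t\Big)^t.$$
The probability that a bad triple exists is therefore at most $\sum_{t\ge1}(C\Lambda^{-2})^t<1$. Fix an outcome with no bad triple.

Given scalars $a_j$, write $y_S=\sum_{j\in S}a_jz_j$ and $y=\sum_{j\le M}a_jz_j$. For nonempty $S$, take $f\in\Phi_S$ with $|f(y_S)|\ge(1-\Lambda^{-2})\|y_S\|$. Order the indices outside $S$ by decreasing $|f(z_j)|$. Let $S'$ consist of those whose rank is less than $(1-1/\Lambda)\#S$. Since no triple is bad,
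$$\sum_{j\notin S\cup S'}|f(z_j)|\le\sum_{t\le M}\frac1{2t\Lambda}\le\frac12 .$$
Consequently
$$(1-\Lambda^{-2})\|y_S\|\le\|y\|+\|y_{S'}\|+\tfrac12\|a\|_\infty,\qquad \#S'<(1-1/\Lambda)\#S.$$

If $S$ is a singleton, then $S'$ is empty, and we obtain $\|a\|_\infty\le4\|y\|$. So in general
$$(1-\Lambda^{-2})\|y_S\|\le3\|y\|+\|y_{S'}\|.$$
Iterating $S\mapsto S'$ reaches the empty set within $\Lambda^2$ steps. Thus $\|y_S\|\le C\Lambda^2\|y\|$ for every $S$, which proves (a). ∎

**Optimality of the exponent.** Fix $0<\delta<1/2$ and let $n$ be large. By [15, Proposition 3.1] with $q$ large, for every $V$ with $\dim V\le n^{\delta/2}$ there is an $n$-dimensional space in which every subspace of dimension at least $n^{1/2+\delta}$ contains a $2$-complemented, $2$-isomorphic copy of $V$.

Take $V$ to be the space of operators on $\ell_2^k$, with $k=\lfloor n^{\delta/4}\rfloor$. Its Gordon–Lewis constant is at least $c\sqrt k$ [6]. Every basis of each of these subspaces then has unconditional constant at least $c'n^{\delta/8}$.

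### Proof of Theorem B(b)

Take the sequence $(z_j)$ just constructed. It is $U$-unconditional with $U=C\log^2n$, and $1\le\|z_j\|\le2$. Put $P=\lfloor n^{1/15}\rfloor$. For large $n$ the sequence has at least $P^7$ members.

Choose disjoint index sets $S_1,\dots,S_{P^3}$ of size $P^4$ successively, each maximizing $\psi$ among the $P^4$-element sets of unused indices. The numbers $\psi(S_i)$ are nonincreasing and lie in $[1,2P^4]$. Since $2^P>2P^4$, some run of $P^2$ consecutive sets has all its values in $[\tau/2,\tau]$, where $\tau$ is the first value of the run.

Restrict to the union $I$ of this run. Then $\psi(S)\le\tau$ whenever $\#S\le P^4$. So, for $f$ in the dual unit ball, the $P^4$ largest numbers $|f(z_j)|$, $j\in I$, sum to at most $\tau$. The others are each at most $\tau/P^4$, and there are at most $P^6$ of them, so their Euclidean norm is at most $\tau/P$. It follows that
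$$\chi(P^2)\le2\tau .$$

Split the run into $P$ groups of $P$ sets, with unions $I_1,\dots,I_P$, and put $y_l=\sum_{j\in I_l}\varepsilon_jz_j$.

*Case 1: $\mathbb E\|y_l\|\ge40\tau/\eta$ for every $l$.* The norm $N(a)=\mathbb E\|\sum a_ly_l\|$ is invariant under changes of sign, and $N(a)\ge40\tau\|a\|_\infty/\eta$. By Lemma 1, for each $a$,
$$\mathbb P\Big(\Big|\big\|\textstyle\sum a_ly_l\big\|-N(a)\Big|>\eta N(a)\Big)\le4e^{-P^2/4}.$$
The unit sphere of $N$ has an $\eta$-net of at most $(3/\eta)^P$ points. By a union bound and (F5), some outcome $(y_l)$ is a $K$-unconditional sequence of length $P$. This is more than required.

*Case 2: $\mathbb E\|y_l\|<40\tau/\eta$ for some $l$.* Then $\psi(I_l)\le40U\tau/\eta$. Take an extremal signed sum on each of the $P$ sets in this group, and multiply it by $2/\tau$. These vectors form a $(D,0)$-system with $D=80U/\eta$.

Apply Proposition 7(a) with $\lambda=1$ and
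$$L=\big\lceil n^{1/(16d\log\log\log n)}\big\rceil,\qquad m=L^d.$$
For large $n$ we have $3\le D<L$ and
$$\frac{\log P}{\log m}=\Big(\frac{16}{15}+o(1)\Big)\log\log\log n>\log\log D+C_1 .$$
Hence $X$ contains a $K$-symmetric sequence of length $m\ge n^{1/(16\log\log\log n)}$. Such a sequence is $K$-unconditional. ∎
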